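\documentclass[11pt]{article}
\usepackage{times}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\qed}{\hbox{\rule{6pt}{6pt}}}
\newenvironment{proof}{\paragraph{Proof}}{\hfill\qed\par\medskip}

\newcounter{invari}
\newenvironment{invariants}{\begin{enumerate}\setlength{\itemsep}{1pt}
\setcounter{enumi}{\value{invari}}
\renewcommand\theenumi{(\roman{enumi})}
\renewcommand\labelenumi\theenumi}{\setcounter{invari}{\value{enumi}}\end{enumerate}}

\newcommand\tO{{\widetilde O}}
\newcommand\E{\mathbb{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\cK{\mathcal{K}}
\newcommand\Id{\mathrm{Id}}
\newcommand\tail{\overline\Phi}
\newcommand\eps{\varepsilon}
\newcommand\ip[2]{\langle #1,#2\rangle}
\newcommand\capmatch{\textnormal{\sf cap-and-match}}

\begin{document}

\title{Coloring 3-colorable graphs with $O(n^{0.136})$ colors}
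\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a randomized polynomial time algorithm that colors every 3-colorable
graph on $n$ vertices with $O(n^{0.136})$ colors. The best previous bound was
$O(n^{0.1537})$, by Deguchi, Kawarabayashi, Yoneda, and Yoneda. Our algorithm
solves a semi-definite program and applies two known roundings to the solution.
It needs no separate treatment of high degrees. The gain comes from an entropy
analysis of a random walk that exists whenever both roundings fail.
\end{abstract}

\section{Introduction}
A school has fitted all its exams into three time slots with no student having
a clash, and then it loses the timetable. With two slots, the timetable would be
easy to rebuild, since placing one exam forces the place of every exam that
shares a student with it. With three slots there is always a choice, and
knowing that a solution exists seems to be of little help. The school has to
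settle for more slots, and the question is how many.

Finding a 3-coloring of a 3-colorable graph is NP-hard \cite{GJS76}, so we ask
how few colors can be guaranteed in polynomial time for a graph with $n$
vertices. Wigderson \cite{Wig83} showed at STOC'82 that $O(n^{1/2})$ colors
suffice, and Blum \cite{Blum94} reached $\tO(n^{3/8})$ at FOCS'90. At FOCS'94,
Karger, Motwani, and Sudan \cite{KMS98} brought in semi-definite programming
(SDP) and obtained $\tO(n^{1/4})$. Since then, the best algorithms have used SDP
for low degrees and combinatorics for high degrees. Blum and Karger \cite{BK97}
obtained $\tO(n^{3/14})$ this way. Better SDP rounding gave $O(n^{0.2111})$, by
Arora, Chlamt\'a\v{c}, and Charikar \cite{ACC06} at STOC'06, and
$O(n^{0.2072})$, by Chlamt\'a\v{c} \cite{Chl07} at FOCS'07.

At FOCS'12, Kawarabayashi and Thorup \cite{KT12} improved the combinatorial
side. Their algorithm uses $\tO(n^{4/11})$ colors on its own, and
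$O(n^{0.2049})$ colors together with SDP (this is the figure in the proceedings
version). They later reached $O(n^{0.19996})$ \cite{KT17} and, with Yoneda at
STOC'24, $\tO(n^{0.19747})$ \cite{KTY24}. In 2026 the SDP side moved again.
Bansal, Huang, and Lee \cite{BHL26} obtained the exponent $0.19539$, Makarychev
and Makarychev \cite{MM26} $0.17794$, Narang and Tang \cite{NT26} $0.1751$, and
Anand \cite{Ana26} $4/23$. The best bound so far is $O(n^{0.1537})$, due to
Deguchi, Kawarabayashi, Yoneda, and Yoneda \cite{DKYY26}, who rely on
\cite{KTY24} for high degrees.

On the negative side, it is NP-hard to find a 5-coloring \cite{BBKO21}, and a
recent preprint \cite{OAI26} extends this to every constant number of colors.
The basic SDP relaxation has solutions for graphs that need $n^{0.157}$ colors
\cite{FLS04}, so any further gain must use more about 3-colorings than that
relaxation knows.

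In this paper we show that $O(n^{0.136})$ colors suffice. Like the algorithm of
\cite{DKYY26}, ours is randomized and uses SDP. It does not use any of the
combinatorial algorithms for high degrees.

\paragraph{Techniques}
We use two known roundings. The first is that of \cite{KMS98} in the version of
\cite{ACC06}: take the vertices whose vectors have a large projection on a
random Gaussian, and delete a maximal matching. The second is Chlamt\'a\v{c}'s
\cite{Chl07} SDP version of Blum's \cite{Blum94} second neighborhood argument:
take the vertices that the SDP considers about 50\% likely, or more, to share
the color of a root.

If the first rounding fails, then a typical vertex can answer a typical Gaussian
with an edge pointing in its direction. Composing such answers along a walk is
an idea of \cite{ACC06}, inspired by Arora, Rao, and Vazirani \cite{ARV09}. It
was pushed to walks of arbitrary length in \cite{NT26,DKYY26}, which are the
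works closest to ours. There, composition is controlled by union bounds and
Ehrhard's inequality, with a loss that grows with the degree.

We instead turn the deleted matchings into a reversible random walk, and describe
each answer as a drift added to a Brownian motion. The noise under one drift can
carry the next, much as in superposition coding \cite{Cov72}. The loss is now
governed by how well a step can be predicted from the Brownian motion. If steps
are hard to predict, the graph must have more than $n$ vertices. If they are
easy to predict, two steps have so much entropy that the second rounding
succeeds.

Two simple facts about 3-colorings are behind this. Place the colors on a
circle, so that every edge makes a turn of $\pm120^\circ$. The first fact,
familiar from height functions of 3-colorings, is that the total turn along two
edges depends only on the end points. The second is that the tangents at the two
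ends of an edge always meet at $60^\circ$. Our SDP enforces both.

\section{Preliminaries including ingredients from Gaussian analysis}
Throughout, $G=(V,E)$ is a 3-colorable graph on $n$ vertices, with $n$ large.
All $o(1)$ terms tend to zero with $n$, uniformly over graphs and SDP solutions.
All vector spaces are Euclidean and of finite dimension. We write $\tail(t)$ for
the probability that a standard normal variable exceeds $t$.

\paragraph{Progress}
Of Blum's \cite{Blum94} types of progress we need only one, an independent set of
size $\Omega(n^{0.864})$. If we can always find such a set, give it a new color,
and remove it, then $O(n^{0.136})$ colors halve the number of vertices. Summing
over the halvings, $O(n^{0.136})$ colors suffice for the whole graph.

\paragraph{Entropy}
We write $H$ for entropy and $I$ for mutual information, with natural logarithms.
Let $Z$ take finitely many values. For a random vector $\xi$, let $D(\xi\mid Z)$
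be the relative entropy of the conditional law of $\xi$ with respect to the
standard Gaussian, averaged over $Z$. For a random path $B=(B_\tau)_{0\le\tau\le1}$
we define $D(B\mid Z)$ in the same way, with respect to standard Brownian motion.
Then $D(B_1\mid Z)\le D(B\mid Z)$, and for both vectors and paths we have the
chain rule
\[D(\xi\mid Z,Z')=D(\xi\mid Z)+I(\xi;Z'\mid Z).\]
We will use Talagrand's transportation inequality, applied for each value of $Z$.
\begin{lemma}[\cite{Tal96}]\label{lem:transport}
Given $(Z,\xi^\circ)$ and fresh randomness, we can generate a standard Gaussian
$\xi$ that is independent of $Z$ and has
$\E|\xi-\xi^\circ|^2\le 2D(\xi^\circ\mid Z)$.
\end{lemma}

\paragraph{Drifts}
All Brownian motions are standard and run for time $1$. For vector valued random
processes we write
\[[P,Q]=\E\int_0^1\ip{P_\tau}{Q_\tau}\,d\tau,\qquad \|P\|^2=[P,P].\]
A random vector is viewed as a process that is constant in time. We write
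$\int P$ for the process $\tau\mapsto\int_0^\tau P_\sigma\,d\sigma$. We say that
$P$ is {\em adapted to $(Z,B)$\/} if $P_\tau$ is a function of $Z$ and the past
$B_{\le\tau}$.

The next two lemmas are classical. The first is F\"ollmer's construction, again
applied for each value of $Z$. Its drift is a smooth function of $(\tau,B_\tau)$
for $\tau<1$, which is why it can be computed from the noise $W$.
\begin{lemma}[\cite{Fol85,Leh13}]\label{lem:follmer}
Suppose that each conditional law of $\xi$ given $Z$ has bounded density with
respect to the standard Gaussian. Let $W$ be a Brownian motion independent of
$Z$. There is a process $U$, adapted to $(Z,W)$ by a rule depending only on the
conditional law, such that $B=W+\int U$ has the following properties. The pair
$(Z,B_1)$ is distributed as $(Z,\xi)$. Given $(Z,B_1)$, the path $B$ is a
Brownian bridge from $0$ to $B_1$. Finally, $D(\xi\mid Z)=\frac12\|U\|^2$.
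\end{lemma}
The second says that relative entropy is the energy of the part of the drift that
an observer can see. It is the innovation theorem combined with Girsanov's formula.
\begin{lemma}[{\cite[Chapter 7]{LS01}}]\label{lem:filter}
Let $W$ be a Brownian motion for a filtration in which $Z$ is known at time $0$.
Let $U$ be progressively measurable with $\|U\|<\infty$, and let $B=W+\int U$.
Then
\[D(B\mid Z)=\tfrac12\|\widehat U\|^2\le\tfrac12\|U\|^2,\qquad\text{where }
\widehat U_\tau=\E[U_\tau\mid Z,B_{\le\tau}].\]
\end{lemma}
Finally, a square integrable function of a Brownian path is an orthogonal sum of
components $F_0,F_1,\ldots$ of Hermite degree $0,1,\ldots$, where $F_0$ is its
mean. If $B$ and $W^*$ are independent Brownian motions and
$W=cB+\sqrt{1-c^2}\,W^*$, then Mehler's formula \cite[Chapter 4]{Jan97} says that
\begin{equation}\label{eq:mehler}
\E[F_\ell(B)\mid W]=c^\ell F_\ell(W).
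\end{equation}

\section{Our coloring algorithm}
\paragraph{The vectors}
For all vertices $u,v$, we compute a unit vector $x_u$ in a space $\cK$, a vector
$s_{uv}$ of length at most $1$, and a unit vector $y_{uv}$. With $\cH$ the span
of the $s_{uv}$, we also compute linear maps $J_u:\cH\to\cK$. We require the
following.
\begin{invariants}
\item\label{inv:vertex} For each vertex $u$, we have $J_u^TJ_u=\Id$ and
$J_u^Tx_u=0$.
\item\label{inv:edge} For each edge $uv$, we have $|s_{uv}|=1$, $s_{vu}=-s_{uv}$,
and $x_v=-\frac12x_u+\frac{\sqrt3}2J_us_{uv}$.
\item\label{inv:angle} For each edge $uv$, we have $J_u^TJ_v=-\frac12\Id$.
\item\label{inv:sum} For any two edges $uv$ and $vw$, we have
$s_{uv}+s_{vw}=-2s_{uw}$.
\item\label{inv:same} For each vertex $u$ and each edge $vw$, we have
$\ip{y_{uv}}{y_{uw}}=-\frac13\left(1+4\ip{x_u}{x_v+x_w}\right)$.
\end{invariants}
A 3-coloring gives a solution in which $\cK$ is the complex plane and $\cH$ is
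the real line. Let $x_u$ be the color of $u$, written as a cube root of unity.
Put $J_ua=iax_u$ and $s_{uv}=\frac2{\sqrt3}\operatorname{Im}(\bar x_ux_v)\in\{0,\pm1\}$.
Put $y_{uv}=1$ if $u$ and $v$ have the same color, and $y_{uv}=-1$ otherwise.
Each requirement is then checked by listing the possible colors.

To find a solution, we represent $J_u$ by the vectors $J_us_{vw}$. All the
requirements become linear constraints on the inner products of $O(n^3)$ vectors.
For example, \ref{inv:angle} says that
$\ip{J_us_{ab}}{J_vs_{a'b'}}=-\frac12\ip{s_{ab}}{s_{a'b'}}$ for all $a,b,a',b'$.
So this is an SDP of polynomial size. As is customary, we describe the algorithm
in exact arithmetic.\footnote{With finite precision, take orthonormal vectors
$e_{ab}$ and $\eta=n^{-20}$, and solve the SDP with exponentially small error.
Append $\eta e_{ab}$ to $s_{ab}$ and $\eta\,x_u\otimes e_{ab}$ to $J_us_{ab}$,
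which makes the maps $J_u$ well conditioned. After normalizing,
\ref{inv:vertex} holds exactly and the other identities hold within $n^{-10}$ in
norm. This affects only the $o(1)$ terms below.}

\paragraph{Cap-and-match}
The subroutine $\capmatch$ takes a vertex set, a unit vector for each of its
vertices, and a threshold. It draws a standard Gaussian $g$, and forms the
{\em cap\/} of vertices whose vectors have inner product at least the threshold
with $g$. It finds a maximal matching in the cap, greedily in a fixed order of
the edges, and returns the unmatched vertices of the cap.

\paragraph{Global and local calls}
Let $\eps=10^{-4}$, and define $t$ by
\begin{equation}\label{eq:t}
\tail(t)=n^{-0.136},\qquad\text{so that}\qquad t^2/2=(0.136+o(1))\ln n.
\end{equation}
The {\em global call\/} applies $\capmatch$ to $V$ with the vectors $x_v$ and
threshold $t$. The {\em local call\/} at a root $u$ applies it to
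\[\Gamma_u=\{v\in V:\ip{x_u}{x_v}\ge\tfrac14-\eps\}\]
with the vectors $y_{uv}$ and threshold $t'=\sqrt{8\eps\ln n}$. The algorithm
repeats these $n+1$ calls until one of them returns at least $n^{0.864}/4$
vertices.

\section{Correctness}\label{sec:correct}
Every call returns an independent set, because the matching is maximal. The issue
is the running time. If some call returns at least $n^{0.864}/2$ vertices in
expectation, then it returns at least $n^{0.864}/4$ vertices with probability at
least $n^{-0.136}/4$, and we are done in expected polynomial time.

We therefore assume, for a contradiction, that {\em every call returns fewer than
$n^{0.864}/2$ vertices in expectation}. The global cap has expected size
$n\tail(t)=n^{0.864}$, so the expected number of matched vertices in it is at
least $n\tail(t)/2$. For the local calls we get the following, as in
\cite{Chl07}.
\begin{lemma}\label{lem:local}
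Every root $u$ has $|\Gamma_u|\le n^{0.8645}$.
\end{lemma}
\begin{proof}
By \ref{inv:same}, an edge $vw$ inside $\Gamma_u$ has
$|y_{uv}+y_{uw}|^2\le16\eps/3$. It lies in the cap only if
$\ip g{y_{uv}+y_{uw}}\ge2t'$, which has probability at most
$\exp(-3t'^2/(8\eps))=n^{-3}$. So the expected size of the output is at least
$|\Gamma_u|\,\tail(t')-1=|\Gamma_u|\,n^{-4\eps-o(1)}-1$. This exceeds $n^{0.864}$
if $|\Gamma_u|>n^{0.864+5\eps}$.
\end{proof}

\section{From failure to a random walk}
Consider the global call. We pick a Gaussian $g$ and an ordered pair $(u,v)$ that
is matched under $g$, with probability proportional to the Gaussian density at
$g$. The law of $(g,u,v)$ does not change if we swap $u$ and $v$.

The normalizing constant is at least $n\tail(t)/2$, and a vertex has at most one
partner. So the law of $(g,u)$ is at most twice the {\em reference law}, in which
$u$ is uniform and $g$ is a standard Gaussian conditioned on $\ip g{x_u}\ge t$.
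Under the reference law, $\ip g{x_u}-t$ is nonnegative with mean $O(1)$, and by
\ref{inv:vertex}, $J_u^Tg$ is a standard Gaussian independent of $u$. Hence
\begin{equation}\label{eq:reference}
\E\ip g{x_u}=t+O(1),\qquad D(g\mid u)\le\ln(2/\tail(t)),\qquad
D(J_u^Tg\mid u)\le\ln2.
\end{equation}
We want two random edges at the same vertex to be very rarely negatively
correlated. A standard energy increment argument achieves this.
\begin{lemma}\label{lem:states}
We can split the neighbors of each vertex into at most $2^t$ classes so that the
following holds. Let $X$ consist of $u$ and the class of $v$ at $u$, and let
$\lambda_X$ be the largest eigenvalue of the covariance matrix of $s_{uv}$ given
$X$. Then $\E\lambda_X=o(1)$.
\end{lemma}
\begin{proof}
Start with one class at each vertex, and let $\phi_X=\E[s_{uv}\mid X]$. In each
round, split every class by the sign of $\psi=\ip{s_{uv}-\phi_X}{e_X}$, where
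$e_X$ is a unit eigenvector for $\lambda_X$. Since $|\psi|\le2$, we have
$\E[\,|\psi|\mid X]\ge\lambda_X/2$. The round therefore increases $\E|\phi_X|^2$
by at least $\E\lambda_X^2/4$. As $\E|\phi_X|^2\le1$, we reach
$\E\lambda_X^2\le4/t$ within $t$ rounds.
\end{proof}
We fix these classes and call $X$ a {\em state}. Let $Y$ be the state at the
other end, consisting of $v$ and the class of $u$ at $v$. A state used as a
subscript of $x$, $s$, $J$ or $\Gamma$ stands for its vertex. We write
\[s=s_{XY}\qquad\text{and}\qquad\phi_X=\E[s\mid X].\]
The class has entropy $O(t)$, so \eqref{eq:reference} and the chain rule give:
\begin{invariants}
\item\label{inv:sym} The triples $(g,X,Y)$ and $(g,Y,X)$ have the same law.
\item\label{inv:mean} $\E\ip g{x_X}=t+O(1)$ and $H(X)\le\ln n+O(t)$.
\item\label{inv:div} $D(g\mid X)\le t^2/2+O(t)$ and $D(J_X^Tg\mid X)=O(t)$.
\end{invariants}

\paragraph{The walk}
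Let $X_0,X_1,X_2$ be the Markov chain in which both $(X_0,X_1)$ and $(X_1,X_2)$
are distributed as $(X,Y)$. By \ref{inv:sym} it is stationary and reversible. We
abbreviate $x_{X_i}$ and $J_{X_i}$ to $x_i$ and $J_i$. The failure of the local
calls enters our proof only through the next bound.
\begin{lemma}\label{lem:upper}
$H(X_2\mid X_0)\le(0.8645+o(1))\ln n$.
\end{lemma}
\begin{proof}
Condition on $X_1$. The unit vectors $a=s_{X_1X_0}$ and $b=s_{X_1X_2}$ are then
independent, with the same mean $\phi$ and the same covariance matrix $C$. So
$\ip ab$ has mean $|\phi|^2\ge0$ and variance
$\operatorname{tr}C^2+2\phi^TC\phi\le2\lambda_{X_1}$. By \ref{inv:edge} we have
$\ip{x_0}{x_2}=\frac14+\frac34\ip ab$. Chebyshev's inequality and Lemma
\ref{lem:states} now show that the vertex of $X_2$ lies in $\Gamma_{X_0}$ with
probability $1-o(1)$. The claim follows from Lemma \ref{lem:local}, since the
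class adds only $O(t)=o(\ln n)$ to the entropy.
\end{proof}

\section{Entropy constraints for one step}\label{sec:one}
We will measure drifts in units of $\mu$ and entropies in units of $\Lambda$,
where
\begin{equation}\label{eq:units}
\mu=\sqrt3\,t,\qquad\Lambda=\mu^2/2=(0.408+o(1))\ln n.
\end{equation}

\paragraph{Running a step}
By \ref{inv:div} and Lemma \ref{lem:transport}, we can generate from $(X,J_X^Tg)$
a standard Gaussian $\xi$ in $\cH$ that is independent of $X$ and satisfies
\begin{equation}\label{eq:close}
\E|\xi-J_X^Tg|^2=O(t)=o(\mu^2).
\end{equation}
We apply Lemma \ref{lem:follmer} to $\xi$ with $Z=(X,Y)$. From any Brownian motion
$W$ in $\cH$ that is independent of $(X,Y)$, we get a {\em drift\/} $r$ adapted to
$(X,Y,W)$ and an {\em output}
\[B=W+\mu\int r.\]
We call this {\em running the step $(X,Y)$ on the noise $W$}. The output is a
bridge to a standard Gaussian that is independent of $X$. So $B$ is a Brownian
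motion independent of $X$, and Lemma \ref{lem:filter} gives, for almost all $\tau$,
\begin{equation}\label{eq:hidden}
\E[r_\tau\mid X,B_{\le\tau}]=0.
\end{equation}
The output does carry information about $Y$, namely
$I(B;Y\mid X)=D(\xi\mid X,Y)=\Lambda\|r\|^2$. What is left we call the {\em spare
entropy\/}:
\begin{equation}\label{eq:spare}
\delta=H(Y\mid X,B)/\Lambda=H(Y\mid X)/\Lambda-\|r\|^2.
\end{equation}

\paragraph{Predicting a step}
The {\em prediction\/} of the step is the process $f_\tau=\E[s\mid X,B_{\le\tau}]$.
We put
\[q=\|f\|^2\qquad\text{and}\qquad p=\E|\phi_X|^2.\]
By \ref{inv:edge} we have $J_Xs=(x_X+2x_Y)/\sqrt3$, so \ref{inv:sym} and
\ref{inv:mean} give $\E\ip{J_X^Tg}s=\mu+O(1)$. Also $\mu[r,s]=\E\ip\xi s$, since
$W$ is independent of $s$. With \eqref{eq:close} and \eqref{eq:hidden}, we get
\begin{equation}\label{eq:products}
[r,s]=1+o(1),\qquad[r,f]=0,\qquad[s,f]=q.
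\end{equation}
We also need the prediction that $Y$ would make about {\em its\/} next step if it
were shown the noise $W$. Write $f_\tau=\sum_{\ell\ge0}F_{\ell,\tau}(X,B)$, where
the $\ell$th term has Hermite degree $\ell$ in $B_{\le\tau}$. Define processes
\[(h_\ell)_\tau=F_{\ell,\tau}(Y,W)\qquad\text{and}\qquad
h(c)=\sum_{\ell\ge0}c^\ell h_\ell.\]
The pair $(Y,W)$ is distributed as $(X,B)$, so the $h_\ell$ are orthogonal, and
$h_0=\phi_Y$. For $\ell\ge1$, the process $h_\ell$ has mean zero given $(X,Y)$. By
\ref{inv:edge} and \ref{inv:sym} we have $\E[s\mid Y]=-\phi_Y$. Hence
\begin{equation}\label{eq:h}
\sum_{\ell\ge0}\|h_\ell\|^2=q,\qquad\|h_0\|^2=p,\qquad[s,h_0]=-p,\qquad
[s,h_\ell]=0\ \text{ for }\ell\ge1.
\end{equation}

\paragraph{Spare entropy}
The cheapest drift allowed by \eqref{eq:products} has $\|r\|^2=1+o(1)$. We now
show that any extra energy comes with spare entropy.The reason is that the two ends of an edge see the same Gaussian $g$ from
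different angles. Projecting a drift in this way is the method that Lehec
\cite{Leh13} used for the Brascamp--Lieb inequality.
\begin{lemma}\label{lem:spare}
$\delta\ge\frac13(\|r\|^2-1)-\frac14[r,h_0]-\frac3{128}\,p-o(1)$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:follmer} to $g$ with $Z=(X,Y)$, and write the drift as
$2t(x_X+x_Y)+\mu R$. By \ref{inv:sym}, swapping $X$ and $Y$ does not change $R$,
so $\|J_X^TR\|=\|J_Y^TR\|$. We have $|x_X+x_Y|=1$ and $\ip{x_X+x_Y}{x_X}=\frac12$,
so \ref{inv:mean} gives $[R,x_X]=[R,x_Y]=o(1)$. Thus
$D(g\mid X,Y)=2t^2+\Lambda(\|R\|^2+o(1))$, and by \ref{inv:div},
\begin{equation}\label{eq:full}
H(Y\mid X)\ge D(g\mid X,Y)-D(g\mid X)\ge\Lambda\left(1+\|R\|^2-o(1)\right).
\end{equation}
Applying $J_X^T$, we see that $J_X^Tg$ is distributed as the end point of a
Brownian motion with drift $\mu(s+J_X^TR)$. By data processing and Lemma
\ref{lem:filter},
\[\Lambda\|r\|^2=I(\xi;Y\mid X)\le I(J_X^Tg;Y\mid X)\le D(J_X^Tg\mid X,Y)
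\le\Lambda\|s+J_X^TR\|^2.\]
Since $[s,J_X^TR]=[x_X+2x_Y,R]/\sqrt3=o(1)$, this says that
\begin{equation}\label{eq:projected}
\|J_X^TR\|^2\ge\|r\|^2-1-o(1).
\end{equation}
By \ref{inv:vertex} and \ref{inv:angle}, the maps $J_X+J_Y$ and $(J_X-J_Y)/\sqrt3$
are isometries with orthogonal ranges. With $Q=(J_X+J_Y)^TR$, Bessel's inequality
and the parallelogram law give
\[\|R\|^2\ge\|Q\|^2+\tfrac13\|(J_X-J_Y)^TR\|^2
=\tfrac43\|J_X^TR\|^2+\tfrac23\|Q\|^2.\]
Together with \eqref{eq:spare}, \eqref{eq:full}, and \eqref{eq:projected}, this
yields $\delta\ge\frac13(\|r\|^2-1)+\frac23\|Q\|^2-o(1)$.

Expanding $\frac23\|Q+\frac3{16}h_0\|^2\ge0$, we get
$\frac23\|Q\|^2\ge-\frac14[Q,h_0]-\frac3{128}p$. It remains to compute $[Q,h_0]$.
By \ref{inv:edge} we have $(J_X+J_Y)^T(x_X+x_Y)=0$. Using \ref{inv:sym} and then
\eqref{eq:close},
\[\mu[Q,h_0]=\E\ip{J_X^Tg+J_Y^Tg}{\phi_Y}=\E\ip{J_X^Tg}{\phi_Y+\phi_X}
=\E\ip\xi{\phi_Y+\phi_X}+o(\mu).\]
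Here $\E\ip\xi{\phi_X}=0$ and $\E\ip\xi{\phi_Y}=\mu[r,h_0]$, so
$[Q,h_0]=[r,h_0]+o(1)$.
\end{proof}

\section{Composing two steps}
We now put both steps of the walk into one Brownian motion. Fix $c\in[0,1]$, and
let $W'$ and $W^*$ be Brownian motions in $\cH$, independent of each other and of
the walk.

We work backwards. First run the step $(X_1,X_2)$ on the noise $W'$, and let $s'$,
$r'$, $f'$, and $B'$ be its edge vector, drift, prediction, and output. By the
Markov property, $B'$ is a Brownian motion independent of $(X_0,X_1)$. Hence so is
\[W=cB'+\sqrt{1-c^2}\,W^*.\]
We may therefore run the step $(X_0,X_1)$ on the noise $W$. This is an exact copy
of the step in Section \ref{sec:one}, whatever $c$ is, and we keep the names $s$,
$r$, $f$, $B$, and $h_\ell$ for it. We call the whole construction {\em composition
with strength $c$}.
\begin{lemma}\label{lem:compose}
If $P$ is adapted to $(X_0,X_1,W)$ and $\|P\|<\infty$, then
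\[[P,r']=0\qquad\text{and}\qquad[P,s']=[P,f']=[P,h(c)].\]
In particular, this holds for $P=s,r,f$, and $[s,s']=[s,f']=-p$.
\end{lemma}
\begin{proof}
Given $X_1$, the second step is independent of $(X_0,W^*)$. So given
$(X_0,X_1,B'_{\le\tau},W^*_{\le\tau})$, which determines $P_\tau$, the mean of
$s'$ is $f'_\tau$, and the mean of $r'_\tau$ is zero by \eqref{eq:hidden}. By
\eqref{eq:mehler}, the mean of $f'_\tau$ given $(X_0,X_1,W_{\le\tau})$ is
$h(c)_\tau$. The last claim follows from \eqref{eq:h}.
\end{proof}

\paragraph{The second neighborhood is large}
By \ref{inv:sum}, an observer who knows $X_0$ and $X_2$, but not $X_1$, still
knows $s+s'$. This is roughly the total drift of the two steps, so $X_2$ carries
much of the information in both.
\begin{lemma}\label{lem:near}
\[\frac{H(X_2\mid X_0)}\Lambda\ge\delta+1.44+0.51\|r\|^2+0.7475\,q+1.62\,p
+[\,1.8\,r+2.07f,\ h(0.7)\,]-o(1).\]
\end{lemma}
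\begin{proof}
Compose with strength $c$. We bound the two terms of
\[H(X_2\mid X_0)=H(X_2\mid X_0,B)+I(X_2;B\mid X_0).\]
The Brownian motion $W^\circ=cW'+\sqrt{1-c^2}\,W^*$ is independent of the walk,
and
\[W=W^\circ+\mu\int cr',\qquad B=W^\circ+\mu\int(r+cr').\]
Both drifts are adapted to the walk together with $(W',W^*)$, so Lemma
\ref{lem:filter} applies to both.

For the first term, it gives
$I(X_2;W\mid X_0,X_1)=D(W\mid X_0,X_1,X_2)\le c^2\Lambda\|r\|^2$. Since $B$ is a
function of $(X_0,X_1,W)$, the Markov property and \eqref{eq:spare} give
\begin{equation}\label{eq:first}
H(X_2\mid X_0,B)\ge H(X_2\mid X_0,X_1,W)\ge
\Lambda\left(\delta+(1-c^2)\|r\|^2\right).
\end{equation}

For the second term, take constants $\alpha,\beta$ and let
$T=\beta(s+s')-\alpha f$. By \ref{inv:sum}, $T$ is adapted to $(X_0,X_2,B)$. As
$B$ is a Brownian motion independent of $X_0$, Lemma \ref{lem:filter} gives
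\begin{equation}\label{eq:second}
I(X_2;B\mid X_0)=D(B\mid X_0,X_2)\ge\Lambda\left(2[r+cr',T]-\|T\|^2\right).
\end{equation}
By \eqref{eq:products} and Lemma \ref{lem:compose},
\begin{align*}
[r+cr',T]&=\beta(1+c)+\beta[r,h(c)]+o(1),\\
\|T\|^2&=2\beta^2(1-p)-2\alpha\beta\left(q+[f,h(c)]\right)+\alpha^2q.
\end{align*}
Adding \eqref{eq:first} and \eqref{eq:second} with $c=0.7$, $\beta=0.9$, and
$\alpha=1.15$ proves the lemma.
\end{proof}

\paragraph{The graph is large}
The next lemma plays the role of the long walks in \cite{NT26,DKYY26}. We start
from a state that is as well aligned with a Gaussian as possible, and use the fact
that further steps cannot improve the alignment. Looking two steps ahead lets us
benefit from \ref{inv:angle} a second time.
\begin{lemma}\label{lem:far}
\[\frac{H(X)}\Lambda\ge\delta+2.88-2.88\,(q-p)+[\,1.2\,r-1.44f,\ h(0.5)\,]-o(1).\]
\end{lemma}
\begin{proof}
We first compose the two steps inside $\cK$. Let $K^2$ be a Brownian motion in
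$\cK$ that is independent of the walk. Run the second step on the noise
$W'=J_1^TK^2$, and put
\[K^1=K^2+\mu J_1\int r'=J_1B'+(\Id-J_1J_1^T)K^2.\]
Given $(X_0,X_1)$, the last summand is independent of $(X_2,W')$. So $K^1$ is a
Brownian motion independent of $(X_0,X_1)$. Run the first step on the noise
$W=-J_0^TK^1$, and put
\[K^0=K^1-\mu J_0\int r=-J_0B+(\Id-J_0J_0^T)K^1.\]
Given $X_0$, the last summand is independent of $(X_1,W)$. So $K^0$ is a Brownian
motion independent of $X_0$. The same two independence statements give
\begin{align}
\E[s\mid X_0,K^0_{\le\tau}]&=f_\tau,&
\E[s'\mid X_0,X_1,K^1_{\le\tau}]&=f'_\tau,\label{eq:predict}\\
H(X_1\mid X_0,K^0)&=\Lambda\delta,&
H(X_2\mid X_0,X_1,K^1)&=\Lambda\delta.\label{eq:left}
\end{align}
By \ref{inv:angle} we have $W=\frac12B'+\frac{\sqrt3}2W^*$, where
$W^*=-\frac2{\sqrt3}J_0^T(\Id-J_1J_1^T)K^2$ is a standard Brownian motion
independent of $W'$ and the walk. So this is composition with strength $\frac12$.
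We write $h=h(0.5)$.

Next we choose the start. Call a coupling of $X$ with a standard Gaussian $z$ in
$\cK$ {\em admissible\/} if $H(X\mid z)\ge\Lambda\delta$. The independent coupling
is admissible, since $\Lambda\delta\le H(Y)=H(X)$. Let $M<\infty$ be the supremum
of $\E\ip z{x_X}$ over admissible couplings, and take one with value at least
$M-1$. We realize it by Lemma \ref{lem:follmer}, with $Z=X_0$ and noise $K^0$.
This gives a drift $\mu U$ adapted to $(X_0,K^0)$ such that
\begin{equation}\label{eq:z}
z=K^2_1+\mu\int_0^1(U_\tau-J_0r_\tau+J_1r'_\tau)\,d\tau,\qquad
\Lambda\|U\|^2=I(z;X_0)\le H(X)-\Lambda\delta.
\end{equation}

Now $z$ is a function of $(X_0,K^0)$, and hence also of $(X_0,X_1,K^1)$. By
\eqref{eq:left}, both $(X_1,-z)$ and $(X_2,z)$ are admissible couplings, so their
values are at most $M$. Therefore $\E\ip zw\ge-\frac32$ for the vector
\[w=\tfrac32x_0+\tfrac12x_1-x_2=x_0+\tfrac{\sqrt3}2(J_0s-J_1s'),\]
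where the second form follows from \ref{inv:edge}. Since $K^2$ is independent of
$w$, \eqref{eq:z} turns this into
\[[U,w]\ge[r,J_0^Tw]-[r',J_1^Tw]-o(1).\]
Here $J_0^Tw=\frac{\sqrt3}2(s+\frac12s')$, while $J_1^Tw$ is $-\frac{\sqrt3}2s'$
plus a function of $(X_0,X_1)$. By \eqref{eq:products} and Lemma
\ref{lem:compose},
\[[U,w]\ge\sqrt3\left(1+\tfrac14[r,h]\right)-o(1).\]

The process $U$ is adapted both to $(X_0,K^0)$ and to $(X_0,X_1,K^1)$. So
\eqref{eq:predict} gives $[U,w]=[U,\widehat w]$, where
$\widehat w=x_0+\frac{\sqrt3}2(J_0f-J_1f')$. We have $J_0^Tx_0=0$,
$J_1^Tx_0=-\frac{\sqrt3}2s$, and $J_0^TJ_1=-\frac12\Id$. Hence
\[\|\widehat w\|^2=1+\tfrac32q+\tfrac32[s,f']+\tfrac34[f,f']
=1+\tfrac32(q-p)+\tfrac34[f,h].\]
Expanding $\|U-0.8\sqrt3\,\widehat w\|^2\ge0$, we conclude that
\[\|U\|^2\ge4.8\left(1+\tfrac14[r,h]\right)
-1.92\left(1+\tfrac32(q-p)+\tfrac34[f,h]\right)-o(1).\]
The lemma follows from the bound on $\|U\|^2$ in \eqref{eq:z}.
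\end{proof}

\section{Balancing the two bounds}
Lemma \ref{lem:near} is strong when $q$ is large, and Lemma \ref{lem:far} is
strong when $q$ is small. We combine them in the quantity
\[\Sigma=\frac{H(X_2\mid X_0)+0.42\,H(X)}\Lambda.\]
By Lemma \ref{lem:upper}, \ref{inv:mean}, and \eqref{eq:units},
\begin{equation}\label{eq:small}
\Sigma\le\frac{0.8645+0.42}{0.408}+o(1)\le3.1483+o(1).
\end{equation}
The opposite bound only needs two squares to be completed.
\begin{lemma}\label{lem:balance}
$\Sigma\ge3.1497-o(1)$.
\end{lemma}
\begin{proof}
Add Lemma \ref{lem:near} to $0.42$ times Lemma \ref{lem:far}, and bound the
resulting $1.42\,\delta$ by Lemma \ref{lem:spare}. With $j=0.51+1.42/3=59/60$, we
get
\begin{equation}\label{eq:sum}
\Sigma\ge2.1762-0.4621\,q+2.7963\,p+j\|r\|^2+2[r,A]+2[f,A']-o(1),
\end{equation}
where
\[A=0.9\,h(0.7)+0.252\,h(0.5)-0.1775\,h_0,\qquad
A'=1.035\,h(0.7)-0.3024\,h(0.5).\]
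Let $e=1.1\,s-0.75f$. By \eqref{eq:products} and \eqref{eq:h}, we have
$[r,e]=1.1+o(1)$, $\|e\|^2=1.21-1.0875\,q$, and $[s,A]=-0.9745\,p$. Expanding
$\|j(r-e)+A\|^2\ge0$ gives
\begin{align*}
j\|r\|^2+2[r,A]&\ge j\left(2[r,e]-\|e\|^2\right)+2[e,A]-\|A\|^2/j\\
&\ge0.9735+1.0693\,q-2.1439\,p-1.5\,[f,A]-\|A\|^2/j-o(1).
\end{align*}
When we insert this in \eqref{eq:sum}, the terms with $f$ add up to $2[f,A'']$,
where $A''=A'-0.75A$. We use $2[f,A'']\ge-0.02\,q-50\|A''\|^2$, and obtain
\begin{equation}\label{eq:last}
\Sigma\ge3.1497+0.587\,q+0.652\,p-\tfrac{60}{59}\|A\|^2-50\|A''\|^2-o(1).
\end{equation}

Write $A=\sum_\ell a_\ell h_\ell$ and $A''=\sum_\ell b_\ell h_\ell$. Then
$a_0=0.9745$ and $b_0=0.001725$, and for $\ell\ge1$,
\[a_\ell=0.9\cdot0.7^\ell+0.252\cdot0.5^\ell,\qquad
b_\ell=0.36\cdot0.7^\ell-0.4914\cdot0.5^\ell>0.\]
We have $b_2<0.054$, $b_3<0.063$, $b_4<0.056$, and $b_\ell<0.36\cdot0.7^5<0.061$
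for $\ell\ge5$. By \eqref{eq:h} and orthogonality, each non-constant term of
\eqref{eq:last} is a combination of the numbers $\|h_\ell\|^2$. The coefficients
compare as follows.
\[\begin{array}{c|c|c|c|c}
\ell&a_\ell&b_\ell&\frac{60}{59}a_\ell^2+50b_\ell^2&
\text{coefficient in }0.587\,q+0.652\,p\\[2pt]\hline
0&0.9745&<0.002&<0.970&1.239\\
1&0.756&0.0063&<0.584&0.587\\
\ge2&\le0.504&<0.063&<0.460&0.587
\end{array}\]
In each row the last entry exceeds the one before it, so the non-constant terms of
\eqref{eq:last} have a nonnegative sum.
\end{proof}
For large $n$, Lemma \ref{lem:balance} contradicts \eqref{eq:small}. The
assumption made in Section \ref{sec:correct} is therefore false, and we have
proved the following.
\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given a 3-colorable graph with $n$ vertices,
finds an independent set of size $\Omega(n^{0.864})$ in expected polynomial time.
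\end{theorem}
Removing such sets repeatedly gives our coloring.
\begin{corollary}\label{cor:main}
There is a randomized algorithm that, given a 3-colorable graph with $n$ vertices,
finds a proper coloring with $O(n^{0.136})$ colors in expected polynomial time.
\end{corollary}

\paragraph{What is not proved}
The natural goal is $n^\alpha$ colors in polynomial time for every fixed
$\alpha>0$. We neither prove nor refute that this is possible. Even if composition
had no loss at all, that is, with $r=s$ and $f=0$, the argument of Lemma
\ref{lem:far} would give only $H(X)\ge3\Lambda$, which corresponds to the exponent
$1/9$. We also do not improve the bound $\tO(n^{4/11})$ of \cite{KT12} for
algorithms that avoid SDP.

\end{document}
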